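\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Nn{\mathcal{N}}
\def\Ss{\mathcal{S}}
\def\om{\omega}
\def\ga{\gamma}
\def\ka{\kappa}
\def\ep{\varepsilon}
\def\ind{\operatorname{ind}}
\def\av{\operatorname{av}}
\def\hb{\hfill$\blacksquare$}
\numberwithin{equation}{section}

\title[Closed characteristics on convex bodies]{Two closed characteristics on the boundary of every convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
{\it We prove that the boundary of every convex body in $\R^{2n}$ $(n\ge 2)$ carries at least two geometrically distinct simple closed characteristics. Neither smoothness nor strict convexity is assumed. In $\R^4$ the same bound holds for every Lipschitz star-shaped hypersurface, and if there are only finitely many simple closed characteristics, then two of them have an irrational ratio of periods. This settles Ekeland's conjecture in its original $C^1$ form for $n=2$, and confirms an expectation of \c{C}ineli, Ginzburg and G\"urel.}
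\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

We study the number of closed characteristics on hypersurfaces of $\R^{2n}$ which need not be smooth. The problem comes from a conjecture in Ekeland's book \cite[p.~198]{Eke}, according to which a compact convex hypersurface of class $C^1$ has at least $n$ closed characteristics. An ellipsoid with rationally independent squared semi-axes has exactly $n$.

Let $J$ be the standard complex structure of $\R^{2n}$ and let $\om(u,v)=\langle Ju,v\rangle$. We call $\Sigma\subset\R^{2n}$ a {\it Lipschitz star-shaped hypersurface} if $\Sigma=H^{-1}(1)$ for a locally Lipschitz function $H$ which is positive away from the origin and satisfies $H(\rho z)=\rho^2H(z)$ for $\rho\ge0$. This class contains the compact $C^1$ hypersurfaces which surround the origin and are transverse to the rays. After a translation it also contains the boundary of any {\it convex body}, that is, of any compact convex set with non-empty interior. In that case $H$ is convex.

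Let $\partial H$ be the generalized gradient of Clarke \cite{Cla2}. It is the gradient when $H$ is $C^1$, and the subdifferential when $H$ is convex. A {\it closed characteristic} on $\Sigma$ is a pair $(\tau,y)$, where $\tau>0$ and $y:\R/\tau\Z\to\Sigma$ is a Lipschitz map with
\begin{equation}\label{1.1}
\dot y(t)\in J\partial H(y(t))\qquad\text{for a.e. }t.
\end{equation}
It is {\it simple} if $y$ is injective. Two closed characteristics are {\it geometrically distinct} if their images differ. We write $\Nn(\Sigma)$ for the number of geometrically distinct simple closed characteristics. {\it Ekeland's conjecture} then reads
\begin{equation}\label{1.2}
\Nn(\Sigma)\ge n\qquad\text{for every compact convex $C^1$ hypersurface }\Sigma\subset\R^{2n}.
\end{equation}

In 1978, Rabinowitz \cite{Rab} and Weinstein \cite{Wei} found one closed characteristic, in the star-shaped and in the convex case respectively. Clarke \cite{Cla1} extended the existence theorem to all convex bodies. Closed characteristics of non-smooth bodies have since become important in the study of symplectic capacities, billiards and polytopes (cf. \cite{AO}, \cite{HK}, \cite{ChH}).

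For sufficiently smooth hypersurfaces with positive curvature, multiplicity is now well understood. In 1987 and 1988, Ekeland and Hofer \cite{EH}, Ekeland and Lassoued \cite{ELd} and Szulkin \cite{Szu} obtained a second closed characteristic. In 2002, Long and Zhu \cite{LZ} raised the bound to $[n/2]+1$. The bound $n$ was reached for $n=3$ in \cite{WHL} and for $n=4$ in \cite{Wan}. In 2024, \c{C}ineli, Ginzburg and G\"urel \cite{CGG} proved it for all $n$ and all smooth dynamically convex hypersurfaces. For smooth star-shaped hypersurfaces in $\R^4$, two closed characteristics were found in \cite{CGH}, \cite{GHHM} and \cite{LiL}. We refer to \cite{CGG2} and \cite{FZ} for recent work in the smooth case.

All these multiplicity theorems rely on the linearized flow, which does not exist below the class $C^2$. They do not pass to the limit under approximation either, since the closed characteristics of the approximating hypersurfaces may have unbounded periods, or may converge to iterates of one curve. The remark on smoothness in \cite[Section 1.1]{CGG} points out that the $C^1$ problem is left open. It states the expectation that the bound $n$ holds for $C^1$ star-shaped hypersurfaces in $\R^4$, and that it may fail in higher dimensions. As far as we know, a second closed characteristic on a $C^1$ convex hypersurface has been obtained only under additional assumptions, such as the pinching condition of Ekeland and Lasry \cite{ELy}.

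\subsection{Main results}

Our first theorem gives a second closed characteristic in every dimension, with no hypothesis besides convexity.

\medskip

{\bf Theorem 1.1.} {\it Let $\Sigma$ be the boundary of a convex body in $\R^{2n}$ $(n\ge2)$. Then $\Nn(\Sigma)\ge2$.}

\medskip

In $\R^4$ convexity can be dropped. The next theorem proves the statement expected in \cite{CGG}, in a class larger than $C^1$.

\medskip

{\bf Theorem 1.2.} {\it Every Lipschitz star-shaped hypersurface $\Sigma\subset\R^4$ satisfies $\Nn(\Sigma)\ge2$.}

\medskip

{\bf Theorem 1.3.} {\it Let $\Sigma\subset\R^4$ be a Lipschitz star-shaped hypersurface with $\Nn(\Sigma)<+\infty$. Then two of its simple closed characteristics have an irrational ratio of periods.}

\medskip

Each of Theorems 1.1 and 1.2 proves the conjecture (\ref{1.2}) for $n=2$, where the bound is sharp. For $n\ge3$ we improve the lower bound from one to two, and the full bound (\ref{1.2}) remains open.

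\subsection{Outline of the proof}

We use the counting principle which Duan and Xie \cite{DX} apply to closed geodesics on positively curved Finsler spheres. An iterate of an isolated closed orbit can account for only one unit of the Fadell--Rabinowitz index. So if the index grows over some window by more than the number of iterates available there, another orbit exists. In \cite{DX} such windows are found by Morse index estimates and the common index jump theorem. Neither tool is available here, and we produce a window by an explicit construction.

Suppose that a convex body has only one simple closed characteristic $y$, of period $1$. Let $p$ be a large prime.

First, we consider the sublevel sets of Clarke's dual action below the level $p$. Only the iterates $y,y^2,\dots,y^{p-1}$ occur there, and $\Z_p$ acts freely near them. Hence these sets have $\Z_p$-index at most $p-1$ (Claim 1 in Section 4.1).

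Second, we concatenate $p$ copies of $y$, each with its own size and starting point. This gives loops at the level $p$ or below, and the variations about $y^p$ with mean zero have $p-1$ complex parameters. Since $y$ cannot be translated within $\Sigma$, each copy can be opened by a small vector $d$, and up to an error $o(|d|)$ the cost is an explicit linear function of $d$ (Lemma 3.2).

Finally, we choose these vectors so that the copies drift slowly along a closed polygon. One part of the drift lowers the action whenever the copies differ from each other. Another part takes place in a symplectic plane transverse to the cone over $y$, and supplies one more complex parameter. The result is a free $\Z_p$-sphere of index $p$ strictly below the level $p$ (Theorem 3.4), which is a contradiction.

Theorem 3.4 is a non-smooth substitute for the fact that the mean index of a closed characteristic on a positively curved hypersurface exceeds $2$ (cf. \cite{EH}, \cite{ELd}). The idea of moving a high iterate slowly in a transverse direction goes back to Bangert \cite{Ban} and Hingston \cite{Hin1}, \cite{Hin2}.

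For Theorems 1.2 and 1.3 we make the same count with ECH capacities, following Cristofaro-Gardiner and Hutchings \cite{CGH}. Their proof that consecutive values differ needs smoothness. We replace it by a perturbation argument of the kind used for closing lemmas by Irie \cite{Iri} and Hutchings \cite{Hut2}.

\medskip

Throughout, $\N=\{1,2,\dots\}$, $\Z_p=\Z/p\Z$, and $[a]$ is the integer part of $a$. The letter $C$ denotes positive constants which depend only on $H$ and, in Section 3, on $y$. Constants denoted by $C_\ka$ may also depend on a parameter $\ka$.

\section{Non-smooth critical point theory and the Fadell--Rabinowitz index}

\subsection{Closed characteristics on Lipschitz hypersurfaces}

Let $\Sigma=H^{-1}(1)$ be a Lipschitz star-shaped hypersurface. The sets $\partial H(z)$ are compact and convex, and depend upper semicontinuously on $z$. Euler's identity $\langle\xi,z\rangle=2H(z)$ holds for all $\xi\in\partial H(z)$. So every closed characteristic satisfies
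\begin{equation}\label{2.1}
\om(y,\dot y)=2,\qquad C^{-1}\le|\dot y|\le C\qquad\text{a.e.}
\end{equation}
Solutions of (\ref{1.1}) need not be determined by their initial values. The following lemma makes up for this.

\medskip

{\bf Lemma 2.1.} {\it (i) The periods of all closed characteristics are bounded below by a positive constant.

(ii) For any closed characteristic $(\tau,y)$ there are finitely many simple closed characteristics, repetitions allowed, whose periods add up to $\tau$ and whose images have union $y(\R)$.

(iii) Let $(\tau,y)$ be simple, and let $(\tau',z)$ be a closed characteristic with $z(\R)\subset y(\R)$. Then $\tau'\in\tau\N$ and $z=y(\cdot+t_0)$ for some $t_0$.}

\medskip

{\bf Proof.} By (\ref{2.1}), we have $2\tau=\int_0^\tau\om(y-y(0),\dot y)\,dt\le C\tau^2$. This gives (i).

If $y(s)=y(t)$ with $0<t-s<\tau$, then the restrictions of $y$ to $[s,t]$ and to $[t,s+\tau]$ are closed characteristics. We keep splitting in this way. By (i) the process stops, which gives (ii).

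For (iii), write $z=y\circ\phi$ with $\phi:\R\to\R$ continuous. If $s<t$ are close, then $z([s,t])$ contains the simple arc of $y$ between the parameters $\phi(s)$ and $\phi(t)$. Comparing lengths by (\ref{2.1}), we see that $\phi$ is Lipschitz. Since $y$ is Lipschitz and $\dot z\ne0$ a.e., we have $\phi'\neq0$ a.e. Hence the preimage of a null set under $\phi$ is a null set, and the chain rule gives
\[
2=\om(z,\dot z)=\phi'\,\om(y\circ\phi,\dot y\circ\phi)=2\phi'\qquad\text{a.e.}
\]
Thus $\phi(t)=t+t_0$, and $\tau'\in\tau\N$ because $y$ is injective. \hb

\medskip

Let $H_\nu$, $\nu\in\N$, define Lipschitz star-shaped hypersurfaces. We say that $H_\nu$ {\it approximates} $H$ if $H_\nu/H\to1$ uniformly, and if for each $z\ne0$ and $\sigma>0$ the set $\partial H_\nu(z')$ lies in the closed $\sigma$-neighbourhood of $\partial H(z)$ for all $z'$ near $z$ and all large $\nu$.

\medskip

{\bf Lemma 2.2.} {\it (i) The function $H$ is approximated by functions $H_\nu$ which are smooth away from the origin.

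(ii) Suppose that $H_\nu$ approximates $H$. Then the periods of the closed characteristics of $H_\nu^{-1}(1)$ have a positive lower bound independent of $\nu$. Any sequence $(\tau_\nu,y_\nu)$ of them with bounded periods has a subsequence converging to a closed characteristic of $\Sigma$.}

\medskip

{\bf Proof.} For (i), put $H_\nu(z)=\int_{SO(2n)}H(gz)\,d\mu_\nu(g)$, where the $\mu_\nu$ are smooth probability densities whose supports shrink to the identity. The gradient of $H_\nu$ at $z'$ is an average of the vectors $g^T\nabla H(gz')$. So the claim follows from the upper semicontinuity and convexity of $\partial H$.

In (ii), the bounds (\ref{2.1}) are uniform in $\nu$, and so is the bound of Lemma 2.1(i). By the Arzel\`a--Ascoli theorem, a subsequence converges to a pair $(\tau,y)$ with $y(\R)\subset\Sigma$. Fix $t$ and $\sigma>0$. The difference quotients of $y$ over short intervals at $t$ lie in the closed $\sigma$-neighbourhood of $J\partial H(y(t))$, because this set is convex and contains $\dot y_\nu$ on such intervals for large $\nu$. Hence (\ref{1.1}) holds. \hb

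\subsection{The dual action functional}

From now until the end of Section 4.1, the function $H$ is convex. Its Legendre transform $H^*$ is finite, convex, positive away from $0$ and positively homogeneous of degree two. By Fenchel's equality and Euler's identity,
\begin{equation}\label{2.2}
\xi\in\partial H(z)\iff z\in\partial H^*(\xi),\qquad\text{and then}\quad H^*(\xi)=H(z).
\end{equation}
Let $E$ be the Hilbert space of loops $\ga\in W^{1,2}(\R/\Z,\R^{2n})$ with mean zero, with the norm $\|\ga\|_E=\|\dot\ga\|_{L^2}$. The circle $\R/\Z$ acts on $E$ by time shifts. For $c>0$ we define the invariant functionals
\[
I(\ga)=\int_0^1H^*(-J\dot\ga)\,ds,\qquad A(\ga)=\frac12\int_0^1\om(\ga,\dot\ga)\,ds,\qquad \Phi_c=I-cA.
\]
The functional $I$ is convex and continuous, and $I(\ga)\ge C^{-1}\|\ga\|_E^2$. The quadratic form $A$ satisfies $|A(\ga)|\le\|\ga\|_E^2/4\pi$, and its gradient $\nabla A$ is a compact linear operator. Put
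\[
X_c=\{\ga\in E\mid \Phi_c(\ga)<0\}.
\]
These open invariant cones are empty for small $c$. They increase with $c$, and $X_c=\bigcup_{c'<c}X_{c'}$. We call $\ga\ne0$ a {\it $c$-critical loop} if $c\nabla A(\ga)\in\partial I(\ga)$. The next lemma is Clarke's dual action principle \cite{Cla1}.

\medskip

{\bf Lemma 2.3.} {\it Every $c$-critical loop has the form $\ga(s)=\rho z(cs)+e$, where $(c,z)$ is a closed characteristic, $\rho>0$ and $e\in\R^{2n}$.}

\medskip

{\bf Proof.} We have $dA(\ga)\beta=\int\langle\ga,-J\dot\beta\rangle$. The elements of $\partial I(\ga)$ are the functionals $\beta\mapsto\int\langle w,-J\dot\beta\rangle$ with $w\in L^2$ and $w\in\partial H^*(-J\dot\ga)$ a.e. (cf. \cite{Roc}). So there is such a $w$ for which $w-c\ga$ is constant. By (\ref{2.2}), it satisfies $\dot w\in cJ\partial H(w)$.

For a.e. $s$ we have $(H\circ w)'=\langle\xi,\dot w\rangle$ for every $\xi\in\partial H(w)$. Taking $\xi=-J\dot w/c$ shows that $H\circ w$ is a constant $r^2$. Here $r>0$ since $\ga\ne0$. Now $z(t)=w(t/c)/r$ is the required closed characteristic. \hb

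\medskip

The functional $\Phi_c$ is in general not differentiable, and need not satisfy the Palais--Smale condition. A single proximal step will replace the gradient flow.

\medskip

{\bf Lemma 2.4.} {\it Let $c>0$, and let $\ell:E\to\C$ be a continuous real-linear map which does not vanish at any $c$-critical loop. (If there is no such loop, $\ell=0$ is allowed.) Then there are $\ep\in(0,c)$ and a continuous equivariant map $T:E\to E$ such that}
\[
T(X_{c+\ep}\cap\ker\ell)\subset X_{c-\ep}.
\]

{\bf Proof.} Let $T\ga$ be the unique minimizer of the strongly convex functional
\[
\beta\mapsto I(\beta)-c\,dA(\ga)\beta+\frac c2\|\beta-\ga\|_E^2 .
\]
Thus $T$ is the composition of the linear map $\mathrm{id}+\nabla A$ with the proximal map of $I/c$. It is Lipschitz, equivariant and positively homogeneous of degree one, and
\begin{equation}\label{2.3}
c\,(\nabla A(\ga)+\ga-T\ga)\in\partial I(T\ga).
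\end{equation}
We compare the minimum with the value at $\beta=\ga$, and use the identity $A(T\ga)=A(\ga)+dA(\ga)(T\ga-\ga)+A(T\ga-\ga)$. This yields
\begin{equation}\label{2.4}
\Phi_c(T\ga)\le\Phi_c(\ga)-\frac c4\|T\ga-\ga\|_E^2.
\end{equation}

Suppose that no $\ep$ works. Then there are $\ep_\nu\to0$ and $\ga_\nu\in X_{c+\ep_\nu}\cap\ker\ell$ with $\|\ga_\nu\|_E=1$ and $\Phi_{c-\ep_\nu}(T\ga_\nu)\ge0$. So $\Phi_c(\ga_\nu)\le o(1)$ and $\Phi_c(T\ga_\nu)\ge -o(1)$. By (\ref{2.4}) we get $\|T\ga_\nu-\ga_\nu\|_E\to0$.

Passing to a subsequence, we may assume that $\ga_\nu$ converges weakly to some $\ga\in\ker\ell$. Since $A(\ga_\nu)>I(\ga_\nu)/(c+\ep_\nu)$ and $A$ is weakly continuous, $\ga\ne0$. The left side of (\ref{2.3}) at $\ga_\nu$ converges strongly to $c\nabla A(\ga)$, while $T\ga_\nu$ converges weakly to $\ga$. The graph of $\partial I$ is closed under such limits. So $\ga$ is a $c$-critical loop in $\ker\ell$, a contradiction. \hb

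\subsection{The Fadell--Rabinowitz index for $\Z_p$}

Let $p$ be an odd prime, and let $\alpha$ be a generator of $H^2(B\Z_p;\Z_p)$. The index of a $\Z_p$-space $X$ is
\[
\ind X=\inf\{k\ge0\mid \alpha^k=0\ \text{in}\ H^*(X\times_{\Z_p}E\Z_p;\Z_p)\}.
\]
In particular $\ind\emptyset=0$. We need three standard properties. They follow respectively from naturality, from the relative cup product, and from the cohomology ring of a lens space.

\medskip

{\bf Lemma 2.5.} (cf. \cite{FR}) {\it (i) If there is a continuous equivariant map $X\to Y$, then $\ind X\le\ind Y$.

(ii) If $X$ is the union of two open invariant sets $U$ and $V$, then $\ind X\le\ind U+\ind V$.

(iii) If $\Z_p$ acts linearly and freely on $S^{2k-1}$, then $\ind S^{2k-1}=k$.}

\medskip

We let $\Z_p$ act on $E$ by the shift $\ga\mapsto\ga(\cdot+1/p)$.

\section{Broken iterates of a closed characteristic}

In this section $n\ge2$, $H$ is convex, and $(1,y)$ is a simple closed characteristic of period $1$. Put $\xi=-J\dot y$. By (\ref{2.2}), we have $y\in\partial H^*(\xi)$ and $H^*(\xi)=1$ a.e. We assume the following rigidity condition:

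\medskip

{\bf (Rig)} {\it There is no vector $e\ne0$ such that $y(t)+e\in\partial H^*(\xi(t))$ for a.e. $t$.}

\medskip

This condition holds whenever $\Nn(\Sigma)<+\infty$. Indeed, if such a vector $e$ exists, then $y+se\in\partial H^*(\xi)$ for all $s\in[0,1]$. By (\ref{2.2}), the curves $y+se$ are then simple closed characteristics on $\Sigma$, and their images are pairwise different.

For $\rho\ge0$ and $u\in L^2(\R/\Z,\R^{2n})$, define
\[
R_\rho(u)=\int_0^1\big(H^*(\rho\xi+u)-H^*(\rho\xi)-\rho\langle y,u\rangle\big)\,dt.
\]
This functional is convex in $u$ and vanishes at $u=0$. Moreover,
\begin{equation}\label{3.1}
0\le R_\rho(u)\le C(\rho\|u\|_{L^2}+\|u\|_{L^2}^2),\qquad R_\rho(u)=\rho^2R_1(u/\rho)\quad(\rho>0).
\end{equation}

{\bf Lemma 3.1.} {\it For every $\ka>0$ there is a continuous map $b\mapsto u_b$ from $\R^{2n}$ to $L^2(\R/\Z,\R^{2n})$ such that, for all $b$ and all $\rho\ge0$,}
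\[
\int_0^1u_b\,dt=b,\qquad\|u_b\|_{L^2}\le C_\ka|b|,\qquad R_\rho(u_b)\le\ka\rho|b|+C_\ka|b|^2.
\]

{\bf Proof.} The function $m(b)=\inf\{R_1(u)\mid\int u=b\}$ on $\R^{2n}$ is finite, convex and non-negative, and $m(0)=0$. Let $e\in\partial m(0)$. Then $R_1(u)\ge\langle e,\int u\rangle$ for all $u$. Testing with constant vectors times characteristic functions gives $y+e\in\partial H^*(\xi)$ a.e. By (Rig) we get $e=0$. Thus $\partial m(0)=\{0\}$, which means that $m(b)=o(|b|)$ as $b\to0$.

Let $e_1,\dots,e_{2n}$ be the standard basis. We can therefore choose $s>0$ and functions $u_i^\pm$ with $\int u_i^\pm=\pm se_i$ and $R_1(u_i^\pm)\le\ka s/2n$. For $b=\sum b_ie_i$ put
\[
u_b=\frac1s\sum_{i=1}^{2n}\big(\max\{b_i,0\}\,u_i^++\max\{-b_i,0\}\,u_i^-\big).
\]
The first two properties are clear. If $\sum|b_i|\le s$, then $u_b$ is a convex combination of $0$ and the $u_i^\pm$, so $R_1(u_b)\le\ka|b|$. If $\sum|b_i|>s$, then $R_1(u_b)\le C_\ka|b|^2$ by (\ref{3.1}). This proves the third property for $\rho=1$. The general case follows from (\ref{3.1}), since $u_b$ is positively homogeneous in $b$. \hb

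\medskip

For a path $\beta\in W^{1,2}([0,1],\R^{2n})$ with $\beta(0)=0$, define
\[
\Ss(\beta)=\int_0^1H^*(-J\dot\beta)\,dt-\frac12\int_0^1\om(\beta,\dot\beta)\,dt.
\]
We parametrize the cone over $y$ by the map
\[
q:\C\to\R^{2n},\qquad q(\rho e^{2\pi i\theta})=\rho\,y(\theta)\quad(\rho\ge0).
\]

{\bf Lemma 3.2.} {\it For every $\ka>0$ there is a continuous map $(\zeta,d)\mapsto\beta_{\zeta,d}$ from $\C\times\R^{2n}$ to $W^{1,2}([0,1],\R^{2n})$ such that $\beta_{\zeta,d}(0)=0$, $\beta_{\zeta,d}(1)=d$, and}
\begin{equation}\label{3.2}
\Ss(\beta_{\zeta,d})\le\om(q(\zeta),d)+C\ka(1+|\zeta|)|d|+C_\ka|d|^2.
\end{equation}

{\bf Proof.} Write $\zeta=\rho e^{2\pi i\theta}$, and set
\[
b=-Jd,\qquad\chi=\min\{1,\rho/\ka\},\qquad u=\chi u_b+(1-\chi)b.
\]
Define
\[
V(t)=\int_0^tJu(t'+\theta)\,dt',\qquad\beta_{\zeta,d}(t)=\rho\,(y(t+\theta)-y(\theta))+V(t).
\]
Then $\beta_{\zeta,d}(1)=Jb=d$. The path depends continuously on $(\zeta,d)$, because translations act continuously on $L^2$ and $\chi\to0$ as $\zeta\to0$.

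Write $\beta=\beta_{\zeta,d}$. We have $-J\dot\beta=(\rho\xi+u)(\cdot+\theta)$, so
\[
\int_0^1H^*(-J\dot\beta)\,dt=R_\rho(u)+\rho^2+\rho\int_0^1\langle y,u\rangle\,dt.
\]
Using (\ref{2.1}), an integration by parts and $\om(y,Ju)=\langle y,u\rangle$, we also get
\[
\frac12\int_0^1\om(\beta,\dot\beta)\,dt=\rho^2+\rho\int_0^1\langle y,u\rangle\,dt-\om(q(\zeta),d)+\frac12\int_0^1\om(V,\dot V)\,dt.
\]
The last integral is at most $\|u\|_{L^2}^2\le C_\ka|d|^2$ in absolute value. Subtracting, we obtain
\[
\Ss(\beta)\le\om(q(\zeta),d)+R_\rho(u)+C_\ka|d|^2.
\]
By convexity, $R_\rho(u)\le\chi R_\rho(u_b)+(1-\chi)R_\rho(b)$. We estimate the first term by Lemma 3.1, and the second by (\ref{3.1}) together with $(1-\chi)\rho\le\ka$. This gives (\ref{3.2}). \hb

\medskip

Let $p\ge4$ be an integer. For a sequence $x=(x_j)_{j\in\Z_p}$ we write $\av x=\frac1p\sum_jx_j$ and $\|x\|^2=\av|x|^2$. For two sequences $D,D'$ in $\R^{2n}$ put
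\[
B(D,D')=\frac1{2p^2}\sum_{0\le i<j\le p-1}\om(D_i,D'_j),\qquad\text{so that}\quad|B(D,D')|\le\frac12\|D\|\,\|D'\|.
\]
If $\av D=0$, then $B(D,D)$ is the symplectic area of the closed polygon with edges $D_j/p$.

Now let $\zeta=(\zeta_j)$ be a sequence in $\C$, and let $D=(D_j)$ be a sequence in $\R^{2n}$ with $\av D=0$. Put $\beta_j=\beta_{\zeta_j,D_j/p}$. Let $\Gamma:\R/p\Z\to\R^{2n}$ be the loop with mean zero such that $\dot\Gamma(j+t)=\dot\beta_j(t)$ for $t\in[0,1]$. We call the element
\[
\ga_{\zeta,D}(s)=\Gamma(ps)
\]
of $E$ a {\it broken iterate} of $y$. It depends continuously on $(\zeta,D)$. Replacing $(\zeta_j,D_j)$ by $(\zeta_{j+1},D_{j+1})$ for all $j$ replaces it by $\ga_{\zeta,D}(\cdot+1/p)$.

\medskip

{\bf Lemma 3.3.} {\it Broken iterates satisfy}
\[
\frac1p\Phi_p(\ga_{\zeta,D})\le\av\om(q(\zeta),D)-B(D,D)+C\ka(1+\|\zeta\|)\|D\|+\frac{C_\ka}p\|D\|^2.
\]

{\bf Proof.} We have
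\[
I(\ga_{\zeta,D})=p\sum_j\int_0^1H^*(-J\dot\beta_j)\,dt,\qquad
A(\ga_{\zeta,D})=B(D,D)+\sum_j\frac12\int_0^1\om(\beta_j,\dot\beta_j)\,dt.
\]
Hence $\frac1p\Phi_p(\ga_{\zeta,D})=\sum_j\Ss(\beta_j)-B(D,D)$. Now apply (\ref{3.2}) and the Cauchy--Schwarz inequality. \hb

\medskip

The next theorem takes the place of an index estimate for the iterate $y^p$.

\medskip

{\bf Theorem 3.4.} {\it Let $n\ge2$, and let $(1,y)$ be a simple closed characteristic satisfying {\rm(Rig)}. Then for every sufficiently large prime $p$ there is $c<p$ with $\ind X_c\ge p$.}

\medskip

{\bf Proof.} We construct an equivariant map from a free sphere $S^{2p-1}$ to $X_p$. The constants $\ep$, $\delta$, $\ka$ and $p$ below are chosen in this order.

\medskip

{\bf Step 1.} {\it The cone over $y$ near one point.}

\medskip

After a time shift, we may assume that $y$ is differentiable at $0$ and that $\om(y(0),\dot y(0))=2$. Then $q$ is differentiable at $1$, and
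\[
q(1+\eta)=y(0)+L\eta+N(\eta),\qquad L\eta=(\operatorname{Re}\eta)\,y(0)+\frac{\operatorname{Im}\eta}{2\pi}\,\dot y(0),
\]
where $N(\eta)=o(|\eta|)$ as $\eta\to0$. The image $P$ of $L$ is a symplectic plane which contains $y(0)$. Since $n\ge2$, its symplectic complement $P^\om$ contains a symplectic plane. So there is a real-linear map
\[
F:\C\to P^\om\qquad\text{with}\qquad\om(Fw,Fw')=\operatorname{Im}(\bar ww').
\]

The map $q$ is continuous, and $C^{-1}|\zeta|\le|q(\zeta)|\le C|\zeta|$. It is injective, because $H(q(\zeta))=|\zeta|^2$ and $y$ is simple. As $L$ is injective too, there is $a_1>0$ such that
\begin{equation}\label{3.3}
a_1|\eta|\le|q(1+\eta)-y(0)|\le C|\eta|\qquad\text{for all }\eta\in\C.
\end{equation}
In particular $|N(\eta)|\le C|\eta|$ on $\C$. So for each $\sigma>0$ there is $K_\sigma$ with $|N(\eta)|\le\sigma|\eta|+K_\sigma|\eta|^2$ on $\C$. Averaging, we find a function $\mu(\delta)$, independent of $p$, such that $\mu(\delta)\to0$ as $\delta\to0$ and
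\begin{equation}\label{3.4}
\av|N(\eta)|\le\mu(\delta)\|\eta\|\qquad\text{for all sequences }\eta=(\eta_j)\text{ with }\|\eta\|\le\delta.
\end{equation}

{\bf Step 2.} {\it The family of loops.}

\medskip

For $0<\delta<1$ consider the $(2p-1)$-dimensional sphere
\[
S_\delta=\{(\eta,w)\in\C^p\times\C\mid\av\eta=0,\ \|\eta\|^2+|w|^2=\delta^2\}.
\]
The generator of $\Z_p$ acts on it by $((\eta_j),w)\mapsto((\eta_{j+1}),e^{2\pi i/p}w)$. This action is linear, and it is free when $p$ is prime. For $(\eta,w)\in S_\delta$ and $0<\ep<1$, put
\[
\zeta_j=1+\eta_j,\qquad x_j=q(\zeta_j)-\av q(\zeta),\qquad W_j=F(e^{2\pi ij/p}w),\qquad D_j=-\ep Jx_j+W_j.
\]
Then $\av D=0$, and the map
\begin{equation}\label{3.5}
S_\delta\to E,\qquad(\eta,w)\mapsto\ga_{\zeta,D}
\end{equation}
is continuous and equivariant.

Since $\av\eta=0$, we have $\av q(\zeta)=y(0)+\av N(\eta)$. So (\ref{3.3}) and (\ref{3.4}) give
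\begin{equation}\label{3.6}
(a_1-\mu(\delta))\|\eta\|\le\|x\|\le C\|\eta\|,\qquad\|D\|\le C\delta,\qquad\|\zeta\|\le2.
\end{equation}

{\bf Step 3.} {\it The action of the family.}

\medskip

We estimate the main term $Q=\av\om(q(\zeta),D)-B(D,D)$ of Lemma 3.3. As $\av x=0$, we have
\[
\av\om(q(\zeta),-\ep Jx)=\av\om(x,-\ep Jx)=-\ep\|x\|^2.
\]
As $W_j\in P^\om$ and $y(0)+L\eta_j\in P$, it follows from (\ref{3.4}) that
\[
\av\om(q(\zeta),W)=\av\om(N(\eta),W)\le C\mu(\delta)\delta^2.
\]
The number $B(W,W)$ is the area of a positively oriented regular $p$-gon with sides $|w|/p$. Hence
\[
B(W,W)=\frac{|w|^2}{4p\tan(\pi/p)}\ge\frac{|w|^2}{16}.
\]
Expanding $B(D,D)$, we therefore obtain
\[
Q\le-\ep\|x\|^2+\frac{\ep^2}2\|x\|^2+C\ep\|x\|\,|w|-\frac{|w|^2}{16}+C\mu(\delta)\delta^2.
\]
We use $C\ep\|x\||w|\le|w|^2/32+8C^2\ep^2\|x\|^2$, and fix $\ep$ so small that
\[
Q\le-\frac\ep2\|x\|^2-\frac{|w|^2}{32}+C\mu(\delta)\delta^2.
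\]
Recall that $\|\eta\|^2+|w|^2=\delta^2$. By (\ref{3.6}), we can now fix $\delta$ so small that $Q\le-a_2\delta^2$ on $S_\delta$, for some $a_2>0$. The numbers $\ep$, $\delta$ and $a_2$ depend neither on $\ka$ nor on $p$.

Lemma 3.3 and (\ref{3.6}) now yield
\[
\frac1p\Phi_p(\ga_{\zeta,D})\le-a_2\delta^2+C\ka\delta+\frac{C_\ka}p\delta^2\qquad\text{on }S_\delta.
\]
Fix $\ka$ with $C\ka\le a_2\delta/2$. Then the right side is negative for all large $p$. So (\ref{3.5}) takes values in $X_p$. Its image is compact, and therefore lies in $X_c$ for some $c<p$. By Lemma 2.5(i) and (iii), we conclude that $\ind X_c\ge p$. \hb

\section{Proof of main results}

\subsection{Proof of Theorem 1.1}

By \cite{Cla1} and Lemma 2.1(ii), we have $\Nn(\Sigma)\ge1$. A dilation of $\Sigma$ rescales all periods by a common factor. So it suffices to derive a contradiction from the following assumption.

\medskip

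{\bf (H1)} {\it The hypersurface $\Sigma$ bounds a convex body in $\R^{2n}$ $(n\ge2)$, $\Nn(\Sigma)=1$, and $(1,y)$ is a simple closed characteristic on $\Sigma$.}

\medskip

By Lemma 2.1(ii) and (iii), every closed characteristic is then a time shift of an iterate of $y$. By Lemma 2.3, $c$-critical loops exist only for $c=j\in\N$, and they have the form
\begin{equation}\label{4.1}
\ga(s)=\rho\,y(js+s_0)+e,\qquad\rho>0.
\end{equation}
Since $y$ is not constant, there are $v\in\R^{2n}$ and $l\in\N$ such that
\[
\int_0^1\langle v,y(t)\rangle e^{-2\pi ilt}\,dt\ne0.
\]

{\bf Claim 1.} {\it Let $p>l$ be an odd prime. Then $\ind X_c\le p-1$ for every $c<p$.}

\medskip

The function $f(c)=\ind X_c$ is non-decreasing and vanishes for small $c$. If $c\notin\N$, then Lemma 2.4 with $\ell=0$ and Lemma 2.5(i) give $f(c+\ep)\le f(c-\ep)$. So $f$ is constant on each interval $(j-1,j)$.

Now let $c=j\in\{1,\dots,p-1\}$, and put
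\[
\ell(\ga)=\int_0^1\langle v,\ga(s)\rangle e^{-2\pi ijls}\,ds.
\]
This functional does not vanish at the loops (\ref{4.1}), and
\[
\ell(\ga(\cdot+1/p))=e^{2\pi ijl/p}\,\ell(\ga).
\]
As $p$ does not divide $jl$, the map $\ell/|\ell|$ sends $U=\{\ell\ne0\}$ equivariantly to a circle with a free action. Thus $\ind U\le1$.

With $\ep$ and $T$ as in Lemma 2.4, the set $X_{j+\ep}$ is covered by the open invariant sets $U$ and $T^{-1}(X_{j-\ep})$. Lemma 2.5 gives $f(j+\ep)\le f(j-\ep)+1$. By induction, $f\le j$ on $(0,j+1)$ for all $j\le p-1$. This proves Claim 1.

\medskip

{\bf Proof of Theorem 1.1.} Under (H1), the closed characteristic $y$ satisfies (Rig). By Theorem 3.4, for every large prime $p$ there is $c<p$ with $\ind X_c\ge p$. This contradicts Claim 1. Hence $\Nn(\Sigma)\ge2$. \hb

\subsection{Proof of Theorem 1.2 and Theorem 1.3}

Here $n=2$, and $H$ need not be convex. We use the ECH capacities $c_k(W)$, $k\ge0$, of compact four-dimensional Liouville domains $W$. The following facts about them are all that we need.

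\medskip

{\bf Theorem 4.1.} (cf. \cite{Hut1} for (i)--(iii), and \cite{CGH}, \cite{Iri} for (iv)) {\it (i) If $W$ embeds symplectically into the interior of $W'$, then $c_k(W)\le c_k(W')$. For $W\subset\R^4$ and $\rho>0$ we have $c_k(\rho W)=\rho^2c_k(W)$.

(ii) For a disjoint union, $c_k(W\sqcup W')=\max_{i+j=k}(c_i(W)+c_j(W'))$.

(iii) The ball $B(r)=\{\pi|z|^2\le r\}$ satisfies $c_1(B(r))=r$ and $c_k(B(r))\le r\sqrt{2k}$.

(iv) If $W\subset\R^4$ is bounded by a smooth star-shaped hypersurface and $k\ge1$, then $c_k(W)$ is a finite sum of periods of closed characteristics on $\partial W$.}

\medskip

For a Lipschitz star-shaped hypersurface $H^{-1}(1)$, put
\[
c_k(H)=\lim_{\nu\to\infty}c_k(\{H_\nu\le1\}),
\]
where the $H_\nu$ are smooth away from the origin and $H_\nu/H\to1$ uniformly. By Theorem 4.1(i), the limit exists and does not depend on the sequence. Moreover, $c_k(H')\to c_k(H)$ when $H'/H\to1$ uniformly.

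\medskip

{\bf Lemma 4.2.} {\it Let $k\ge1$.

(i) We have $0<c_k(H)\le C\sqrt k$.

(ii) The number $c_k(H)$ is a finite sum of periods of closed characteristics on $H^{-1}(1)$.

(iii) If $H'\le H$ and $H'\ne H$, then $c_{k+1}(H')>c_k(H)$.}

\medskip

{\bf Proof.} Part (i) follows by comparison with balls.

For (ii), take $H_\nu$ from Lemma 2.2(i) and apply Theorem 4.1(iv). By Lemma 2.2(ii), the number of summands is bounded, and along a subsequence each summand converges to a period of a closed characteristic on $H^{-1}(1)$.

In (iii), the open set $\{H'<1<H\}$ is non-empty, so it contains a translate of a ball $B(r)$. Take smooth approximations of $\{H\le1\}$ from inside and of $\{H'\le1\}$ from outside. Then Theorem 4.1(i)--(iii) gives $c_{k+1}(H')\ge c_k(H)+r$. \hb

\medskip

Both theorems will follow once we exclude the following situation.

\medskip

{\bf (H2)} {\it The Lipschitz star-shaped hypersurface $\Sigma\subset\R^4$ satisfies $\Nn(\Sigma)<+\infty$, and there is $a>0$ such that the period of every simple closed characteristic lies in $a\N$.}

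\medskip

Under (H2), let $Z$ be the union of the images of the simple closed characteristics. It is a compact set of finite length, so $Z\ne\Sigma$. By Lemma 2.1(ii), every closed characteristic lies in $Z$ and has its period in $a\N$. Hence $c_k(H)\in a\N$ for all $k\ge1$, by Lemma 4.2(ii).

\medskip

{\bf Claim 2.} {\it Under {\rm(H2)}, we have $c_{k+1}(H)>c_k(H)$ for all $k\ge1$.}

\medskip

Choose a smooth function $g:\R^4\setminus\{0\}\to[0,1]$ which is constant on rays, is not identically zero, and has support disjoint from $Z$. For $0\le s<1$ put $H_s=(1-sg)H$. Since
\[
\partial H_s(z)\subset(1-sg(z))\,\partial H(z)-sH(z)\nabla g(z),
\]
the functions $H_{s_\nu}$ approximate $H$ whenever $s_\nu\to0$.

Let $M=c_{k+1}(H)+1$. For small $s$, no closed characteristic on $H_s^{-1}(1)$ with period at most $M$ meets the support of $g$. Otherwise Lemma 2.2(ii) would produce a closed characteristic on $\Sigma$ which meets this support. So these curves are closed characteristics on $\Sigma$, and their periods lie in $a\N$.

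For small $s$ we also have $c_{k+1}(H_s)\le M$. By Lemma 4.2(ii), it follows that $c_{k+1}(H_s)\in a\N$. This number is continuous in $s$, and hence equals $c_{k+1}(H)$ for small $s$. But $c_{k+1}(H_s)>c_k(H)$ for $s>0$, by Lemma 4.2(iii). This proves Claim 2.

\medskip

{\bf Proof of Theorem 1.2 and Theorem 1.3.} Under (H2), Claim 2 gives $c_k(H)\ge ka$ for all $k$, which contradicts Lemma 4.2(i). So (H2) never holds.

By Lemma 2.1(iii), simple closed characteristics with the same image have the same period. Therefore (H2) would hold if $\Nn(\Sigma)\le1$, and this proves Theorem 1.2. It would also hold if $\Nn(\Sigma)<+\infty$ and all ratios of periods of simple closed characteristics were rational. This proves Theorem 1.3. \hb

\begin{thebibliography}{GHHM}

\bibitem[AO]{AO} S. Artstein-Avidan and Y. Ostrover, Bounds for Minkowski billiard trajectories in convex bodies. {\it Int. Math. Res. Not.} (2014), 165--193.

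\bibitem[Ban]{Ban} V. Bangert, Closed geodesics on complete surfaces. {\it Math. Ann.} 251 (1980), 83--96.

\bibitem[ChH]{ChH} J. Chaidez and M. Hutchings, Computing Reeb dynamics on four-dimensional convex polytopes. {\it J. Comput. Dyn.} 8 (2021), 403--445.

\bibitem[CGG]{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

\bibitem[CGG2]{CGG2} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.

\bibitem[Cla1]{Cla1} F. H. Clarke, Periodic solutions to Hamiltonian inclusions. {\it J. Differential Equations} 40 (1981), 1--6.

\bibitem[Cla2]{Cla2} F. H. Clarke, {\it Optimization and Nonsmooth Analysis}. Wiley, New York, 1983.

\bibitem[CGH]{CGH} D. Cristofaro-Gardiner and M. Hutchings, From one Reeb orbit to two. {\it J. Differential Geom.} 102 (2016), 25--36.

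\bibitem[DX]{DX} H. Duan and D. Xie, On the minimal number of closed geodesics on positively curved Finsler spheres. arXiv preprint, 2024.

\bibitem[Eke]{Eke} I. Ekeland, {\it Convexity Methods in Hamiltonian Mechanics}. Springer, Berlin, 1990.

\bibitem[EH]{EH} I. Ekeland and H. Hofer, Convex Hamiltonian energy surfaces and their periodic trajectories. {\it Comm. Math. Phys.} 113 (1987), 419--469.

\bibitem[ELy]{ELy} I. Ekeland and J.-M. Lasry, On the number of periodic trajectories for a Hamiltonian flow on a convex energy surface. {\it Ann. of Math.} 112 (1980), 283--319.

\bibitem[ELd]{ELd} I. Ekeland and L. Lassoued, Multiplicit\'e des trajectoires ferm\'ees de syst\`emes hamiltoniens convexes. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 4 (1987), 307--335.

\bibitem[FR]{FR} E. R. Fadell and P. H. Rabinowitz, Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems. {\it Invent. Math.} 45 (1978), 139--174.

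\bibitem[FZ]{FZ} Z. Fan and Z. Zhao, Multiple closed characteristics on compact star-shaped hypersurfaces under mean index conditions. arXiv:2611.30783.

\bibitem[GHHM]{GHHM} V. L. Ginzburg, D. Hein, U. L. Hryniewicz and L. Macarini, Closed Reeb orbits on the sphere and symplectically degenerate maxima. {\it Acta Math. Vietnam.} 38 (2013), 55--78.

\bibitem[HK]{HK} P. Haim-Kislev, On the symplectic size of convex polytopes. {\it Geom. Funct. Anal.} 29 (2019), 440--463.

\bibitem[Hin1]{Hin1} N. Hingston, On the growth of the number of closed geodesics on the two-sphere. {\it Int. Math. Res. Not.} (1993), 253--262.

\bibitem[Hin2]{Hin2} N. Hingston, Subharmonic solutions of Hamiltonian equations on tori. {\it Ann. of Math.} 170 (2009), 529--560.

\bibitem[Hut1]{Hut1} M. Hutchings, Quantitative embedded contact homology. {\it J. Differential Geom.} 88 (2011), 231--266.

\bibitem[Hut2]{Hut2} M. Hutchings, Elementary spectral invariants and quantitative closing lemmas for contact three-manifolds. arXiv:2208.01767.

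\bibitem[Iri]{Iri} K. Irie, Dense existence of periodic Reeb orbits and ECH spectral invariants. {\it J. Mod. Dyn.} 9 (2015), 357--363.

\bibitem[LiL]{LiL} H. Liu and Y. Long, The existence of two closed characteristics on every compact star-shaped hypersurface in $\R^4$. {\it Acta Math. Sin. (Engl. Ser.)} 32 (2016), 40--53.

\bibitem[LZ]{LZ} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$. {\it Ann. of Math.} 155 (2002), 317--368.

\bibitem[Rab]{Rab} P. H. Rabinowitz, Periodic solutions of Hamiltonian systems. {\it Comm. Pure Appl. Math.} 31 (1978), 157--184.

\bibitem[Roc]{Roc} R. T. Rockafellar, Integrals which are convex functionals. {\it Pacific J. Math.} 24 (1968), 525--539.

\bibitem[Szu]{Szu} A. Szulkin, Morse theory and existence of periodic solutions of convex Hamiltonian systems. {\it Bull. Soc. Math. France} 116 (1988), 171--197.

\bibitem[Wan]{Wan} W. Wang, Closed characteristics on compact convex hypersurfaces in $\R^8$. {\it Adv. Math.} 297 (2016), 93--148.

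\bibitem[WHL]{WHL} W. Wang, X. Hu and Y. Long, Resonance identity, stability, and multiplicity of closed characteristics on compact convex hypersurfaces. {\it Duke Math. J.} 139 (2007), 411--462.

\bibitem[Wei]{Wei} A. Weinstein, Periodic orbits for convex Hamiltonian systems. {\it Ann. of Math.} 108 (1978), 507--518.

\end{thebibliography}

\end{document}
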